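\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\scl}{\mathrm{scl}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The biharmonic operator with local data]{Determining a bounded first order perturbation of the biharmonic operator from an arbitrary part of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded complex coefficients $A$ and $q$ of the operator $\Delta^2+A\cdot D+q$ on a bounded Lipschitz domain in $\R^n$, $n\ge3$, are determined by the Dirichlet--to--Neumann map with inputs and observations confined to one arbitrary nonempty open subset of the boundary. The same holds for higher powers of the Laplacian, and for the Schr\"odinger operator with a bounded potential. An example shows that uniqueness for the biharmonic operator can fail when inputs and observations lie on disjoint sets.
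\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected open set with Lipschitz boundary. We study the operator
\[
\mathcal L_{A,q}=\Delta^m+A(x)\cdot D+q(x),\qquad D=-i\nabla,
\]
with $A\in L^\infty(\Omega,\C^n)$ and $q\in L^\infty(\Omega,\C)$. The case of main interest is $m=2$. We allow any integer $m\ge1$, with the standing convention that $A=0$ when $m=1$. The Navier boundary conditions correspond to the domain
\[
\cD(\Omega)=\{u:\ \Delta^ju\in H^1_0(\Omega)\text{ for }0\le j<m,\ \Delta^mu\in L^2(\Omega)\}.
\]
On any bounded open set, $\Delta^m:\cD\to L^2$ is an isomorphism and the lower order terms are compact, so $\mathcal L_{A,q}$ is Fredholm of index zero. Suppose that
\begin{itemize}
\item[\textbf{(A)}] $\mathcal L_{A,q}$ is injective on $\cD(\Omega)$.
\end{itemize}
Then for $f=(f_0,\dots,f_{m-1})\in H^{1/2}(\p\Omega)^m$ there is a unique $u$ such that
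\[
\mathcal L_{A,q}u=0,\qquad \Delta^ju\in H^1(\Omega),\quad \Delta^ju|_{\p\Omega}=f_j,\quad 0\le j<m,
\]
and the Dirichlet--to--Neumann map is
\[
\cN_{A,q}f=(\p_\nu\Delta^ju|_{\p\Omega})_{0\le j<m}\in H^{-1/2}(\p\Omega)^m .
\]
For $m=2$ and a smooth boundary, this is the continuous extension of the map defined by means of $H^4$ solutions in \cite{KLU}.

Measurements on the whole boundary determine $A$ and $q$, see \cite{SU} for $m=1$ and \cite{KLU2,As} for $m\ge2$. For $m=2$, Krupchyk, Lassas and Uhlmann \cite{KLU} proved that it suffices to observe $\cN_{A,q}f$ near the front face $\{x\in\p\Omega:(x-x_0)\cdot\nu(x)\le0\}$, where $x_0$ lies outside the closed convex hull of $\Omega$. In their theorem the inputs $f$ range over the whole boundary, $A$ is of class $C^4$, and $\Omega$ is simply connected with smooth connected boundary. This approach, which goes back to \cite{KSU}, was extended to perturbations of higher order in \cite{GK,BKS}. With both inputs and observations restricted, uniqueness is known if the inaccessible boundary is flat \cite{Ya,BK}, or if the coefficients are given near the whole boundary \cite{Ya}. The general case is listed as an open problem in \cite{Liu}.

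For the Schr\"odinger operator, the problem with data on a single open set was solved in \cite{Is} for a flat or spherical inaccessible part, and its linearization was treated in \cite{DKSU,BLU}. In dimension three, \cite{UW} recovers the potential near a strictly convex measured part, under smoothness and support assumptions. The recent preprints of OpenAI \cite{OA1,OA2} determine a smooth metric, and a smooth unitary connection of rank two, from any boundary patch. A related method determines smooth real potentials on a given manifold from full data \cite{CJLT}. These last three works concern second order operators with smooth coefficients.

Our main result places no condition on the measurement set and requires no regularity of the coefficients. Throughout we write $L_j=\mathcal L_{A^{(j)},q^{(j)}}$ and $\cN_j=\cN_{A^{(j)},q^{(j)}}$, $j=1,2$.

\begin{thm}\label{thm_main}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected Lipschitz domain, and let $\Gamma\subset\p\Omega$ be nonempty and open. Let $A^{(j)}\in L^\infty(\Omega,\C^n)$ and $q^{(j)}\in L^\infty(\Omega,\C)$ be such that \textup{(A)} holds for $L_1$ and $L_2$. If
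\[
\cN_1f|_\Gamma=\cN_2f|_\Gamma\quad\text{for all }f\in H^{1/2}(\p\Omega)^m\text{ with }\supp f\subset\Gamma,
\]
then $A^{(1)}=A^{(2)}$ and $q^{(1)}=q^{(2)}$ in $\Omega$.
\end{thm}

For $m=2$ this contains the main theorem of \cite{KLU}. For $m=1$ it solves the local Calder\'on problem for bounded complex potentials in Euclidean domains, which is stated as open in \cite{BLU}.

The proof also covers the clamped plate. If $\p\Omega$ is smooth, let $\mathcal C^\Gamma_j$ be the set of traces $(\p_\nu^ku|_\Gamma)_{0\le k<2m}$ of those solutions $u\in H^{2m}(\Omega)$ of $L_ju=0$ for which $\supp(\p^k_\nu u|_{\p\Omega})\subset\Gamma$, $0\le k<m$.

\begin{thm}\label{thm_clamped}
Let $\Omega$ and $\Gamma$ be as in Theorem \ref{thm_main}, with $\p\Omega$ smooth, and let $L_1$, $L_2$ have bounded coefficients. If $\mathcal C^\Gamma_1=\mathcal C^\Gamma_2$, then $A^{(1)}=A^{(2)}$ and $q^{(1)}=q^{(2)}$ in $\Omega$.
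\end{thm}

By Theorem \ref{thm_main}, inputs on an open set $\Gamma_1$ and observations on an open set $\Gamma_2$ suffice whenever $\Gamma_1\cap\Gamma_2\ne\emptyset$. This last condition cannot be dropped.

\begin{thm}\label{thm_disjoint}
Let $m=2$, $\Omega=(0,1)^n$, and let $\Gamma_1$, $\Gamma_2$ be two opposite open faces. There are operators $L_1\ne L_2$ with $A^{(j)}\in C^1(\overline\Omega)$ and $q^{(j)}\in C(\overline\Omega)$, satisfying \textup{(A)}, such that $\cN_1f|_{\Gamma_2}=\cN_2f|_{\Gamma_2}$ whenever $\supp f\subset\Gamma_1$.
\end{thm}

Examples on cylinders for second order operators are due to Daud\'e, Kamran and Nicoleau \cite{DKN}, and like them we separate variables. We do not know whether an example as in Theorem \ref{thm_disjoint} exists with a smooth boundary.

The general scheme of the proof of Theorem \ref{thm_main} is that of \cite{OA1}. One glues the two Green kernels into a kernel $K(x,y)$ solving one equation in each variable, continues it towards the diagonal, and uses it to transfer local solutions from one equation to the other. In \cite{OA1} the conclusion comes from Taylor expansions of harmonic functions and interpolation of their derivatives, which is not available for bounded coefficients. The two main new steps here are as follows. We show that $K$ grows at most polynomially at the diagonal, by an estimate which tolerates bounded lower order terms. We then show that any polynomial bound is enough, by using complex geometric optics solutions whose parameter is exponentially large compared with the frequency being tested. The Kelvin transform and the passage from exponential decay to a support theorem are used in the spirit of \cite{DKSU}. No result of \cite{OA1,OA2,CJLT} is assumed.

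Section 2 contains the Carleman estimates and an extension theorem for functions solving two equations separately. The kernel $K$ is constructed in Section 3 and estimated in Section 4. Theorems \ref{thm_main} and \ref{thm_clamped} are proved in Section 5, and Theorem \ref{thm_disjoint} in Section 6.

\section{Carleman estimates and continuation from a cross}

Let $L=\mathcal L_{A,q}$, and let $L^tv=\Delta^mv-D\cdot(Av)+qv$ be its transpose. Solutions of $Lu=0$ are taken in $H^1_{\rm loc}$, and solutions of $L^tv=0$ in $L^2_{\rm loc}$. We write $\|\cdot\|_U$ for the norm in $L^2(U)$. On concentric balls with $r\le1$, interior elliptic regularity gives
\begin{equation}\label{eq_int}
\begin{aligned}
r^{|\beta|}\|\p^\beta u\|_{B_r}+r^{n/2}\|u\|_{L^\infty(B_r)}&\le C\|u\|_{B_{2r}},&&|\beta|\le2m,\\
r^{|\beta|}\|\p^\beta v\|_{B_r}&\le C\|v\|_{B_{2r}},&&|\beta|\le2m-1.
\end{aligned}
\end{equation}

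Call a smooth real function $\psi$ a \emph{strict weight} if $\nabla\psi\ne0$ and
\begin{equation}\label{eq_weight}
\psi''(\xi,\xi)+\psi''(\nabla\psi,\nabla\psi)>0\quad\text{when }\xi\perp\nabla\psi,\ |\xi|=|\nabla\psi|.
\end{equation}
This says that the real and imaginary parts of $(\xi+i\nabla\psi)^2$ have positive Poisson bracket at their common zeros. In this form the condition is independent of coordinates and depends only on the conformal class of the metric.

Let $\|u\|_{H^s_\scl}=\|\langle hD\rangle^su\|_{L^2}$. If $\psi$ is a strict weight near a compact set, then for $u$ supported in that set and small $h>0$,
\begin{equation}\label{eq_carl0}
h^{1/2}\|u\|_{H^{s+2}_\scl}\le C\|e^{\psi/h}h^2\Delta e^{-\psi/h}u\|_{H^s_\scl}.
\end{equation}
For $s=0$ this is H\"ormander's estimate, see \cite[Section 3]{LL}. For other $s$ one applies that case to $\chi\langle hD\rangle^su$, where the cutoff $\chi$ equals one near the compact set, and absorbs the errors, which are $\cO(h)\|u\|_{H^{s+2}_\scl}$.

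Let $P=L$ or $P=L^t$. Iterating \eqref{eq_carl0} $m$ times, starting from $s=-1$, we get
\begin{equation}\label{eq_carl}
h^{m/2}\|u\|_{H^{2m-1}_\scl}\le C\|e^{\psi/h}h^{2m}Pe^{-\psi/h}u\|_{H^{-1}_\scl}.
\end{equation}
Indeed, the lower order terms contribute $\cO(h^{2m-1})\|u\|_{H^1_\scl}$ and are absorbed. By density, \eqref{eq_carl} applies to $u\in H^{2m-1}$.

Let $U_0$ and $O$ be open subsets of a bounded open set $U$. We say that $(U_0,O,U)$ \emph{has exponent} $\theta\in(0,1)$ for $P$ if
\begin{equation}\label{eq_three}
\|u\|_O\le C\|u\|_{U_0}^\theta\|u\|_U^{1-\theta}\quad\text{for all }u\in L^2(U)\text{ with }Pu=0.
\end{equation}
By H\"older's inequality, \eqref{eq_three} then holds for solutions with values in a separable Hilbert space.

\begin{prop}\label{prop_three}
Let $\chi\in C_0^\infty(U)$, let $\psi$ be a strict weight near $\supp\chi$, and let $t_0<t<t_1$. Assume that $\psi\le t_1$ on $\supp\chi$, that $\supp\nabla\chi\cap\{\psi\ge t_0\}\subset U_0$, and that $\chi=1$ and $\psi\ge t$ on $O$. Then $(U_0,O,U)$ has exponent $(t-t_0)/(t_1-t_0)$ for $L$ and for $L^t$.
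\end{prop}

\begin{proof}
Apply \eqref{eq_carl} to $e^{\psi/h}\chi u$ and estimate $[P,\chi]u$ by \eqref{eq_int}. This gives
\[
\|u\|_O\le Ce^{(t_1-t)/h}\|u\|_{U_0}+Ce^{-(t-t_0)/h}\|u\|_U
\]
for small $h$, and hence, with a larger $C$, for all $h>0$. Now optimize in $h$.
\end{proof}

Taking $\psi=|x-x_0|^{-1}$ and $\chi$ supported in an annulus, we obtain \eqref{eq_three} for concentric balls $(B_r,B_{2r},B_{4r})$. By a chain of balls, if $U$ is connected, $U_0\ne\emptyset$ and $O\Subset U$, then $(U_0,O,U)$ has some positive exponent. In particular, $L$ and $L^t$ have the unique continuation property from open sets.

As in \cite{OA1}, we work with \emph{product solutions}. By this we mean locally square integrable functions $K(x,y)$ on an open subset of $\R^{2n}$ such that $L_1K(\cdot,y)=0$ for almost all $y$ and $L_2^tK(x,\cdot)=0$ for almost all $x$. On a relatively compact product of balls, such a function belongs to the Hilbert tensor product of the two closed spaces of $L^2$ solutions. Hence \eqref{eq_int} may be applied in both variables, and product solutions have the unique continuation property on connected open sets.

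The next result is proved by the classical method of doubly orthogonal expansions, see \cite{Ze,OA1}.

\begin{prop}\label{prop_cross}
Let $(U_0,O,U)$ have exponent $\theta$ for $L_1$, let $(V_0,O',V)$ have exponent $\theta'$ for $L_2^t$, and assume that $\theta+\theta'>1$. If $K$ is a square integrable product solution on $(U\times V_0)\cup(U_0\times V)$, then there is a product solution on $O\times O'$ which equals $K$ on $O\times(O'\cap V_0)$.
\end{prop}

\begin{proof}
Let $H\subset L^2(U)$ be the space of solutions of $L_1u=0$, and let $R:H\to L^2(U_0)$ be the restriction. For $k\ge0$ let $\Pi_k$ be the spectral projection of $R^*R$ for the interval $(4^{-k-1},4^{-k}]$. Acting in the variable $x$, set
\[
K_k=(R^*R)^{-1}\Pi_kR^*(K|_{U_0\times V}).
\]
This is a product solution on $U\times V$ of norm $\cO(2^k)$. On $U\times V_0$ it equals $\Pi_kK$, and so has norm $\cO(1)$ there. Thus $\|K_k\|_{U\times O'}\le C2^{k(1-\theta')}$. For $u\in\Pi_kH$ we have $\|u\|_O\le C2^{-k\theta}\|u\|_U$, and therefore
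\[
\|K_k\|_{O\times O'}\le C2^{k(1-\theta-\theta')}.
\]
Hence $\sum K_k$ converges in $L^2(O\times O')$. The elements of $\ker R$ vanish on $O$ by \eqref{eq_three}, so the same series converges to $K$ on $O\times V_0$.
\end{proof}

\section{Construction of the mixed Green kernel}

A \emph{Green operator} for $L$ on an open set $U$ is a bounded operator $G$ on $L^2(U)$, with values in $H^{2m}_{\rm loc}$, such that $LGf=f$ for $f\in L^2(U)$ and $GLu=u$ for $u\in H^{2m}_{\rm comp}(U)$. Extension by zero and restriction give a Green operator on each open subset. We say that two Green operators \emph{agree} on a subset if they induce the same operator there.

If $f$ vanishes on $B(x,r)\subset U$, $r\le1$, then $|Gf(x)|\le Cr^{-n/2}\|f\|_U$ by \eqref{eq_int}. Thus, off the diagonal, $G$ has a kernel satisfying
\begin{equation}\label{eq_G}
\int_{|y-x|>r}|G(x,y)|^2\,dy\le Cr^{-n}.
\end{equation}
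This kernel is annihilated by $L$ in $x$ and by $L^t$ in $y$.

We first convert the boundary data into interior data. Extend $A^{(j)}$ and $q^{(j)}$ by zero outside $\Omega$.

\begin{prop}\label{prop_green}
Under the assumptions of Theorem \ref{thm_main} or Theorem \ref{thm_clamped}, there are a connected open set $\Omega'\supset\Omega$ and Green operators $G_j$ for $L_j$ on $\Omega'$ which agree on a ball contained in $\Omega'\setminus\overline\Omega$.
\end{prop}

\begin{proof}
In the case of Theorem \ref{thm_main}, let $\tilde\Omega=\Omega\cup B$, where $B$ is a ball centered on $\Gamma$ with $\overline B\cap\p\Omega\subset\Gamma$, and let $\cD=\cD(\tilde\Omega)$. In the case of Theorem \ref{thm_clamped}, let $\tilde\Omega$ be a smooth domain obtained by pushing $\p\Omega$ outwards over a compact subset of $\Gamma$, and let $\cD=(H^{2m}\cap H^m_0)(\tilde\Omega)$. In both cases $L_j:\cD\to L^2(\tilde\Omega)$ has index zero. Put $E=\tilde\Omega\setminus\overline\Omega$.

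Let $u_1\in\cD$ satisfy $L_1u_1=0$ in $\Omega$. Its Navier, respectively Dirichlet, data on $\p\Omega$ are supported in $\Gamma$. By assumption there is a solution $u$ of $L_2u=0$ in $\Omega$ with these same data and with the same Cauchy data on $\Gamma$. By Green's formula, the extension of $u-u_1|_\Omega$ by zero belongs to $\cD$. Adding it to $u_1$, we obtain
\begin{equation}\label{eq_match}
u_2\in\cD,\qquad u_2=u_1\text{ in }E,\qquad L_2u_2=L_1u_1\text{ in }\tilde\Omega.
\end{equation}
The same is true with the indices interchanged.

Fix a ball $B_0\Subset E$. Let $\phi_1,\dots,\phi_k$ be a basis of $\ker L_1$, and let $v_1,\dots,v_k\in L^2$ be a basis of the annihilator of the range of $L_1$. By unique continuation, there are $\alpha_i,\beta_i\in C_0^\infty(B_0)$ with $\int\alpha_i\phi_l=\int\beta_iv_l=\delta_{il}$. Set $Fu=\sum\beta_i\int\alpha_iu$. If $(L_1+F)u=0$, then pairing with $v_l$ gives $\int\alpha_lu=0$ for all $l$, whence $L_1u=0$ and $u=0$. So $L_1+F$ is invertible.

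If $(L_2+F)u_2=0$, the corresponding $u_1$ in \eqref{eq_match} satisfies $(L_1+F)u_1=0$. Then $u_2=0$ in $E$ and $L_2u_2=0$, so $u_2=0$. Thus $L_2+F$ is invertible too. By \eqref{eq_match}, the functions $(L_j+F)^{-1}f$ coincide in $E$ when $f$ vanishes outside $E$. These inverses induce the required operators on $\Omega'=\tilde\Omega\setminus\overline{B_0}$.
\end{proof}

In Section 5 an inversion will reduce the problem to the following situation. Let
\[
\Sigma=\{1/4<|x|<2\},\qquad \Sigma_+=\{1<|x|<2\}.
\]
\begin{itemize}
\item[\textbf{(H)}] The operators $L_1$, $L_2$ have bounded coefficients and Green operators $G_1$, $G_2$ on $\Sigma$. Both the coefficients and the Green operators agree on $\Sigma_+$.
\end{itemize}
Under (H), the formulas
\begin{equation}\label{eq_K}
K(x,y)=G_1(x,y)\ \text{ if }y\in\Sigma_+,\qquad K(x,y)=G_2(x,y)\ \text{ if }x\in\Sigma_+,
\end{equation}
define a product solution on $(\Sigma\times\Sigma_+)\cup(\Sigma_+\times\Sigma)$ with the diagonal removed.

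\begin{prop}\label{prop_K}
Assume \textup{(H)}. There are $R_0\in(1/2,1)$ and a product solution $K$ on $\{R_0<|x|,|y|<3/2,\ x\ne y\}$ which is given by \eqref{eq_K} when $|x|>1$ or $|y|>1$.
\end{prop}

\begin{proof}
\emph{Step 1. Continuation far from the diagonal.} Let $|y_0|=1$, and put
\[
U=\{1/3<|x|<3/2\}\setminus\overline{B(y_0,1/4)},\qquad V=B(y_0,1/8),
\]
$U_0=U\cap\Sigma_+$, $V_0=V\cap\Sigma_+$, and $O=\{2/5<|x|<3/5\}$. Then $(U_0,O,U)$ has some exponent $\theta>0$. Fix $c>0$ so that the cap $\{|y|\le1,\ y\cdot y_0\ge1-c\}$ lies in $V$. For small $\varepsilon>0$ choose $\chi\in C_0^\infty(V)$, equal to one near the cap, with $y\cdot y_0\le1+\varepsilon$ on its support. Apply Proposition \ref{prop_three} with $\psi=e^{y\cdot y_0}$ and $(t_0,t,t_1)=(e^{1-c},e^{1-\varepsilon},e^{1+\varepsilon})$. If $\varepsilon$ is small, we obtain a neighborhood $O'$ of $y_0$ such that $(V_0,O',V)$ has an exponent greater than $1-\theta$. By Proposition \ref{prop_cross}, $K$ extends to $O\times O'$.

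We may take each $O'$ to be a union of radial segments crossing the unit sphere. The extensions then agree on overlaps, by unique continuation from $|y|>1$. The roles of $x$ and $y$ can be interchanged. By compactness there is $R_*\in(3/4,1)$ such that $K$ extends to a neighborhood of
\[
\{|x|=1/2,\ R_*\le|y|\le3/2\}\cup\{|y|=1/2,\ R_*\le|x|\le3/2\}.
\]

\emph{Step 2. Continuation across a level set of a distance function.} For $M>0$ equip $\R^n$ with the complete metric $e^{2\varphi}dx^2$, where $\varphi=M|x|^2/2$. The curvature of a plane $\Pi$ is
\[
-e^{-2\varphi}\big(2M+|\nabla\varphi|^2-|\nabla_\Pi\varphi|^2\big)<0,
\]
where $\nabla_\Pi\varphi$ is the projection of $\nabla\varphi$ to $\Pi$. By the Cartan--Hadamard theorem, the distance $d(x,y)$ is smooth off the diagonal. Let $d(x_0,y_0)=\lambda>0$. We claim that any product solution $K'$, defined near $(x_0,y_0)$ on the side $d>\lambda$, extends to a full neighborhood of this point.

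Use normal coordinates $x=(x',x_n)$ at $x_0$ and $y=(y',y_n)$ at $y_0$, with the last axes pointing along the joining geodesic, away from the other endpoint. By the first and second variation formulas and the negativity of the curvature, there is $c>0$ such that
\[
d(x,y)-\lambda\ge x_n+y_n+5c(|x'|^2+|y'|^2)-\cO(|x|^3+|y|^3).
\]
Set $\psi_0(x)=x_n+4c|x'|^2-cx_n^2$ and $\psi=\psi_0-c|x|^2$. The first derivatives of the metric vanish at the origin, so $\psi$ is a strict weight there, condition \eqref{eq_weight} being $6c-4c>0$. Fix $r>0$ so small that for $|x|,|y|\le2r$ the weight $\psi$ is strict in both charts, $|\psi_0(x)|\le2|x|$, $K'$ is defined where $d>\lambda$, and
\[
d(x,y)-\lambda\ge\psi_0(x)+\psi_0(y).
\]
For small $\delta>0$ define, in each chart,
\begin{gather*}
U=\{|x|<r,\ \psi_0>-\delta\},\qquad U_0=\{|x|<r,\ \psi_0>\delta+\delta^3\},\\
O=\{|x|<r/2,\ \psi>-\delta^3,\ \psi_0<\delta+3\delta^3\}.
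\end{gather*}
The closure of $(U\times U_0)\cup(U_0\times U)$ lies in $\{d>\lambda\}$.

Let $\chi=\chi_1(\psi_0)\chi_2$. Here $\chi_1\in C_0^\infty(-\delta,\delta+4\delta^3)$ equals one on $[-\delta+\delta^3,\delta+3\delta^3]$, and $\chi_2\in C_0^\infty(\{|x|<r\})$ equals one for $|x|\le r/2$. On $\supp\nabla\chi\setminus U_0$, either $|x|\ge r/2$, or $\psi_0\le-\delta+\delta^3$ and so $|x|\ge\delta/3$. In both cases $\psi<-\delta-c\delta^2/10$ if $\delta$ is small. By Proposition \ref{prop_three}, the triple $(U_0,O,U)$ has exponent
\[
\frac{\delta+c\delta^2/10-\delta^3}{2\delta+c\delta^2/10+4\delta^3}>\frac12 .
\]
Proposition \ref{prop_cross} gives a product solution on $O\times O$. The set $O$ contains the segment $\{se_n:0\le s\le s_0\}$, where $\psi_0(s_0e_n)=\delta+2\delta^3$, and its endpoint lies in $U_0$. By unique continuation, the new solution equals $K'$ along the path $(se_n,se_n)$, $0<s\le s_0$. It therefore equals $K'$ on the whole side $d>\lambda$ in a small neighborhood of the origin. This proves the claim.

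\emph{Step 3. Continuation up to the diagonal.} Let
\[
Z=\{1/2\le|x|,|y|\le3/2\},\qquad Z_\lambda=Z\cap\{d\ge\lambda\},\qquad\lambda_0=2e^{MR_*^2/2}.
\]
The $d$-diameter of $\{|x|\le R_*\}$ is less than $\lambda_0$. By Step 1, $K$ is therefore defined near $Z_{\lambda_0}\cap\p Z$. Call $\lambda\ge\lambda_0$ admissible if there is a product solution near $Z_\lambda$ which equals $K$ near $Z_\lambda\cap\p Z$.

The function $d(0,\cdot)^2$ is strictly convex along geodesics. Hence, if $x\ne y$ and the point of larger modulus is moved radially outwards, $d(x,y)$ has positive derivative. Thus each point of $Z_\lambda$ is joined to $\p Z$ within $Z_\lambda$, and the germ of the solution along $Z_\lambda$ is unique. Large values of $\lambda$ are admissible because $Z_\lambda$ is then empty. Let $\lambda_*$ be the infimum of the admissible values. We have compatible germs at all points of $Z\cap\{d>\lambda_*\}$.

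At a point of $Z$ with $d=\lambda_*$, take the extension from Step 2 if the point is interior, and take $K$ if it lies on $\p Z$. In the latter case there is a direction which leaves $Z$ transversally and increases $d$. On the outer boundary it is the radial direction just described. If, say, $|x|=1/2<|y|<3/2$, one moves $y$ outwards and $x$ slowly inwards. So the nearby points of $Z\cap\{d>\lambda_*\}$ are joined to $\p Z$ by short segments in this set, and their germs are those of $K$. By unique continuation the local solutions fit together near the compact set $Z_{\lambda_*}$. Thus $\lambda_*$ is admissible. If $\lambda_*>\lambda_0$, compactness would make slightly smaller values admissible. Hence $\lambda_0$ is admissible.

Finally, fix $R_*<R<R_0<1$. For $|x|>R_0$ we have
\[
d(x,y)\ge e^{MR^2/2}\min(|x-y|,R_0-R).
\]
Given $\varepsilon>0$, the set $\{R_0<|x|,|y|<3/2,\ |x-y|>\varepsilon\}$ therefore lies in $Z_{\lambda_0}$ when $M$ is large. The outward radial motion also increases $|x-y|$. Unique continuation along it shows that the solutions obtained for different large $M$ agree on this set, and agree with \eqref{eq_K} where the latter applies. Let $\varepsilon\to0$.
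\end{proof}

\section{Estimates near the diagonal}

We use the variables $z=(x+y)/2$ and $w=(x-y)/2$. In this section $\nabla$, $\div$ and $\Delta$ without subscripts refer to $(z,w)\in\R^{2n}$, so that
\[
\Delta_x-\Delta_y=\nabla_z\cdot\nabla_w,\qquad 2(\Delta_x+\Delta_y)=\Delta .
\]
For a large parameter $M$ and an arbitrary real constant $c_0$, put
\begin{equation}\label{eq_not}
\begin{gathered}
\rho=M^{-4},\qquad\varphi(z)=M|z|^2/2+c_0,\\
t=e^{\varphi}|w|,\qquad\ell=|w|-e^{-\varphi},\qquad\omega=t^2(t-1)_+^n .
\end{gathered}
\end{equation}
All integrals are taken over $\{t>1\}=\{\ell>0\}$. The following estimate needs no boundary condition at $t=1$. Its leading part is a form of the Pestov identity \cite{PS} for the negatively curved metric of Section 3. A related estimate from tensor tomography, in terms of spherical harmonics, is used in \cite{OA1}.

\begin{prop}\label{prop_pestov}
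There are $C$ and $M_0$, depending only on $n$, such that for $M\ge M_0$ and all $f\in H^2(\R^{2n})$ supported in $\{|z|<2,\ |w|<\rho\}$,
\begin{equation}\label{eq_pestov}
M\int\omega\,(|\nabla f|^2+\ell^{-2}|f|^2)\le C\int\omega\,\frac{\ell}{|w|}\,(|\Delta_xf|^2+|\Delta_yf|^2).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $f$ is real. Write $\alpha=\nabla_z\varphi=Mz$ and
\begin{gather*}
f=e^{(n-2)\varphi}u,\qquad F=e^{-(n-2)\varphi}(|\Delta_xf|+|\Delta_yf|),\\
W=(t-1)_+^n,\qquad d\mu=e^{(2n-2)\varphi}W\,dz\,dw,\\
I=\int|w|^2(|\nabla u|^2+\ell^{-2}u^2)\,d\mu,\qquad J=\int\ell|w|F^2\,d\mu .
\end{gather*}
Since $|\alpha|\le2M\le1/\ell$, it suffices to prove that $MI\le CJ$.

Let $(\xi,\eta)$ be dual to $(z,w)$. We identify symmetric matrices with quadratic forms in $(\xi,\eta)$, and vector fields with linear forms. For a quadratic form $g$ and a vector field $Y$, integration by parts gives
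\begin{equation}\label{eq_rellich}
-2\int\div(g\nabla u)\,Yu=\int\big(\{g,Y\}-g\div Y\big)(\nabla u),
\end{equation}
where $\{g,Y\}=g_\xi\cdot Y_z+g_\eta\cdot Y_w-g_z\cdot Y_\xi-g_w\cdot Y_\eta$. We shall use this twice.

\emph{The angular derivatives.} Set
\begin{gather*}
\lambda=\frac{\alpha\cdot w}{1+|\alpha|^2|w|^2},\qquad p=\xi\cdot\eta-\lambda(|\xi|^2+|\eta|^2),\\
X=|w|^2\{p,\log t\}=w\cdot\xi+|w|^2\alpha\cdot\eta-2\lambda(w\cdot\eta+|w|^2\alpha\cdot\xi).
\end{gather*}
The choice of $\lambda$ gives $Xt=0$ exactly. Also $\{p,W\}=nWX/(\ell|w|)$. With $g=e^{(2n-2)\varphi}p$ and $Y=WX$, the right hand side of \eqref{eq_rellich} is therefore
\begin{equation}\label{eq_rhs}
\int\Big(Q(\nabla u)+\frac{n(Xu)^2}{\ell|w|}\Big)d\mu,\qquad Q=\{p,X\}-\big((2n-2)X\varphi+\div X\big)p .
\end{equation}

To compute $Q$, write $a_1=\alpha\cdot w$, $a_2=\alpha\cdot\eta$, $a_3=w\cdot\eta$, and consider first the leading parts
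\[
p^0=\xi\cdot\eta-a_1|\eta|^2,\qquad X^0=w\cdot\xi+|w|^2a_2-2a_1a_3 .
\]
We have $X^0\varphi=a_1$ and $\div X^0=-2na_1$, so the corresponding form is $Q^0=\{p^0,X^0\}+2a_1p^0$. Let $H=\xi-a_1\eta+a_2w-a_3\alpha$. Then $H\cdot\eta=p^0$, and
\begin{align*}
p^0_\xi\cdot X^0_z-p^0_z\cdot X^0_\xi&=2M(|w|^2|\eta|^2-a_3^2)=2M|w\wedge\eta|^2,\\
p^0_\eta\cdot X^0_w&=|H-a_1\eta|^2-|a_3\alpha-a_2w|^2,\\
-p^0_w\cdot X^0_\eta&=|\eta|^2(|\alpha|^2|w|^2-2a_1^2).
\end{align*}
Adding these, we find
\[
Q^0=|H|^2+2M|w\wedge\eta|^2+|\alpha\wedge w\wedge\eta|^2,
\]
the last term being the Gram determinant of $\alpha$, $w$, $\eta$.

The remaining parts are
\[
p-p^0=-\lambda|\xi|^2+(a_1-\lambda)|\eta|^2,\qquad X-X^0=2(a_1-\lambda)a_3-2\lambda|w|^2\alpha\cdot\xi,
\]
where $\lambda=\cO(M|w|)$ and $a_1-\lambda=\cO(M^3|w|^3)$. With $\Lambda=|\xi|+|w||\eta|$, we thus have
\begin{align*}
p,\ p^0&=\cO(M|w|^{-1}\Lambda^2),&p-p^0&=\cO(M^3|w|\Lambda^2),\\
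X,\ X^0&=\cO(M|w|\Lambda),&X-X^0&=\cO(M^3|w|^3\Lambda).
\end{align*}
These bounds persist after applying any one of $\p_z$, $|w|\p_w$, $\Lambda\p_\xi$, $|w|^{-1}\Lambda\p_\eta$. Hence $Q-Q^0=\cO(M^4|w|^2\Lambda^2)$. As $\Lambda\le|H|+CM|w||\eta|$ and $|w|\le M^{-4}$, for large $M$ we get
\begin{equation}\label{eq_Q}
Q\ge\tfrac12|H|^2+2M|w\wedge\eta|^2-|w|^2|\eta|^2 .
\end{equation}

On the left hand side of \eqref{eq_rellich}, using $\nabla_w\lambda=\alpha+\cO(M^3|w|^2)$, we have
\begin{align*}
e^{-(2n-2)\varphi}\div(g\nabla u)&=\nabla_z\cdot\nabla_wu+(n-2)\alpha\cdot\nabla_wu-\lambda\Delta u+\cO(|\nabla u|)\\
&=e^{-(n-2)\varphi}(\nabla_z\cdot\nabla_w-\lambda\Delta)f+\cO(|\nabla u|+|u|),
\end{align*}
which is $\cO(F+|\nabla u|+|u|)$. By the Cauchy--Schwarz inequality, the factor $Xu$ is absorbed by the second term in \eqref{eq_rhs}. With $H$ evaluated at $(\xi,\eta)=\nabla u$, we conclude from \eqref{eq_Q} that
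\begin{equation}\label{eq_ang}
\int(|H|^2+M|w\wedge\nabla_wu|^2)\,d\mu\le C(I+J).
\end{equation}

\emph{The radial derivative.} Let $r=|w|$. Use \eqref{eq_rellich} with $g=|\xi|^2+|\eta|^2$ and $Y=S\p_r$, where
\[
S=e^{(2n-2)\varphi}W\ell r^2=e^{(3n-2)\varphi}\ell_+^{n+1}r^2 .
\]
The integrand on the right is
\[
2(\nabla S\cdot\nabla u)\p_ru+2Sr^{-3}|w\wedge\nabla_wu|^2-\big(\p_rS+(n-1)S/r\big)|\nabla u|^2 .
\]
All the coefficients of this form are $\cO(S/\ell)$, and that of $(\p_ru)^2$ is
\[
\p_rS-\frac{(n-1)S}{r}=S\Big(\frac{n+1}\ell-\frac{n-3}r\Big)\ge\frac{4S}\ell .
\]
Moreover, $\p_r(\ell^{n-1}r^{n+1})\ge(n-1)\ell^{n-2}r^{n+1}$, so integration by parts in $r$ gives Hardy's inequality $\int r^2\ell^{-2}u^2d\mu\le C\int r^2(\p_ru)^2d\mu$. It follows that
\[
I\le C\int\big(|w\wedge\nabla_wu|^2+r^2|\nabla_zu|^2+r^2\ell^2|\Delta u|^2\big)d\mu .
\]
Here $|\nabla_zu|\le|H|+CMr|\nabla u|$ and $|\Delta u|\le C(F+M|\nabla u|+M^2|u|)$. Since $\ell\le r\le M^{-4}$, the estimate \eqref{eq_ang} yields $I\le CM^{-1}(I+J)$. For large $M$ this gives $MI\le CJ$.
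\end{proof}

Let $K$ and $R_0$ be as in Proposition \ref{prop_K}, and put $r_0=(1-R_0)/100$. For $r>0$ and $R\ge R_0+2r_0$, define the finite quantity
\[
\cM(r,R)=\|K\|_{\{R\le|z|\le4/3,\ r\le|w|\le r_0\}} .
\]
By \eqref{eq_G} and \eqref{eq_K},
\begin{equation}\label{eq_known}
\cM(r,9/8)\le Cr^{-n/2}.
\end{equation}
We now propagate a polynomial bound into the unit ball.

\begin{prop}\label{prop_poly}
There are $C$ and $N$ such that $\cM(r,R_0+4r_0)\le Cr^{-N}$ for $0<r<r_0$.
\end{prop}

\begin{proof}
Let $s$ be large, and let $\delta\ge1/s$ and $R$ be such that
\[
[R-\delta/2,R+\delta/2]\subset[R_0+2r_0,1].
\]
In \eqref{eq_not} take
\[
M=4s/\delta,\qquad\varphi=M(|z|^2-R^2)/2-\log\rho .
\]
Constants below are independent of $s$, $\delta$ and $R$.

\emph{Step 1. Reduction to a second order system.} Write $a=-iA^{(2)}$, extended by zero outside $\Sigma$, and let $b$ be the Newtonian potential solving $\Delta_yb=\div_ya$ in $\R^n$. Then $b$ is bounded, and the Calder\'on--Zygmund inequality gives $\|\nabla_yb\|_{L^p}\le Cp$ for $2\le p<\infty$, see \cite[Chapter II]{St}. If $L_2^tv=0$, then
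\[
\Delta_y(\Delta_y^{m-1}v-bv)=(a-2\nabla_yb)\cdot\nabla_yv-b\Delta_yv-q^{(2)}v .
\]
Let $\bK$ be the vector with components $K_{jk}$, $0\le j,k<m$, given by
\[
K_{jk}=\Delta_x^j\Delta_y^kK\quad(k<m-1),\qquad K_{j,m-1}=\rho^{1/2}\Delta_x^j(\Delta_y^{m-1}-b(y))K .
\]
The two equations for $K$ imply
\begin{equation}\label{eq_sys}
|\Delta_x\bK|+|\Delta_y\bK|\le C(\rho^{-1/2}|\bK|+|\nabla\bK|+\rho^{1/2}\Theta),
\end{equation}
where $\Theta=|\nabla_yb|\sum_j|\nabla_yK_{j0}|$. By \eqref{eq_int} and Sobolev's inequality, the right hand side is locally square integrable, so $\bK\in H^2_{\rm loc}$. When $m=1$ we have $b=0$ and $\Theta=0$.

\emph{Step 2. The term $\Theta$.} Let
\[
\Xi=\{t>1,\ |w|<\rho,\ |z|<5/4\},\qquad\Xi'=\{t>1,\ |w|<\rho/2,\ |z|<6/5\}.
\]
On $\Xi$ we have $|z|>R$. Cover $\Xi$ by sets $\mathcal B=B(x,r)\times B(y,r)$, with $(x,y)\in\Xi$ and $r=\ell(x,y)/100$, whose doubles $\mathcal B^*$ have bounded overlap. This is possible since $|\nabla\ell|\le2$ near $\Xi$. On each $\mathcal B^*$, the functions $\ell$, $|w|$ and $\omega$ are comparable to their values at the center. On the union $\Xi^*$ of the doubles we have $|z|>R-\rho/2$ and $\rho e^{-M}<|w|<2\rho$.

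Let $m\ge2$ and $p\ge n$. H\"older's and Sobolev's inequalities in $y$, and \eqref{eq_int} for the solution $K_{j0}(x,\cdot)$, give
\[
\|\Theta\|_{\mathcal B}\le Cp\,r^{-n/p}\sum_j\big(\|\nabla_yK_{j0}\|_{\mathcal B}+r\|\nabla^2_yK_{j0}\|_{\mathcal B}\big)\le Cp\,r^{-1-n/p}\|\bK\|_{\mathcal B^*}.
\]
Choose $p=2n\log(e^M/\rho)\le CM$. Then $(\ell/|w|)^{1/2}\ell^{-n/p}\le|w|^{-n/p}\le C$ on $\Xi^*$. Summing over the cover, we obtain
\begin{equation}\label{eq_Theta}
\int_\Xi\omega\frac\ell{|w|}\Theta^2\le CM^2\int_{\Xi^*}\omega\ell^{-2}|\bK|^2 .
\end{equation}

\emph{Step 3. Comparison of two scales.} Let $\chi=\chi_1(z)\chi_2(w/\rho)$ be a cutoff supported in $\{|z|<5/4,\ |w|<\rho\}$ and equal to one on $\{|z|\le6/5,\ |w|\le\rho/2\}$. Only the values on $\{t>1\}$ enter in \eqref{eq_pestov}, so we may apply it to $\chi\bK$. Set
\[
I=\int_{\Xi'}\omega(|\nabla\bK|^2+\ell^{-2}|\bK|^2)<\infty,\qquad I'=\int_{\Xi^*\setminus\Xi'}(|\nabla\bK|^2+|\bK|^2).
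\]
Since $\omega\ell^{-2}\le e^{CM}$ on $\Xi^*$, we get from \eqref{eq_sys} and \eqref{eq_Theta} that
\[
MI\le C(1+\rho M^2)I+e^{CM}I' .
\]
Thus $I\le e^{CM}I'$ when $s$ is large. On $\Xi^*\setminus\Xi'$, either $|w|\ge\rho/2$, or $|z|\ge6/5$ and $|w|\ge\rho e^{-M}$. By \eqref{eq_int} and \eqref{eq_known},
\[
(I')^{1/2}\le e^{CM}\big(1+\cM(\rho/4,R-\rho)\big).
\]
If $|z|\ge R+\delta/2$ and $|w|\ge e^{-s}$, then $t\ge\rho^{-1}e^{M\delta/4-s}\ge2$, so $\omega\ge1$. Hence
\[
\cM(e^{-s},R+\delta/2)\le e^{CM}\big(1+\cM(\rho/4,R-\rho)\big).
\]
For large $s$ we have $\rho\le\delta/2$ and $\rho/4\ge e^{-\sqrt s}$. The function $E(s,R)=\log(2+\cM(e^{-s},R))$, which is nondecreasing in $s$ and nonincreasing in $R$, therefore satisfies
\begin{equation}\label{eq_rec}
E(s,R+\delta/2)\le Cs/\delta+E(\sqrt s,R-\delta/2).
\end{equation}

\emph{Step 4. Iteration.} Fix a large $k_0$ with $2^{-k_0}\le r_0$. Apply \eqref{eq_rec} successively with $s=2^k$ and $\delta=2^{-k}$ for $k>k_0$, starting from the radius $R_0+2r_0$ and using $\sqrt s\le s/2$. We obtain $E(s,R_0+3r_0)\le Cs^2$ for all large $s$. One more application, with $\delta=r_0$, gives
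\[
E(s,R_0+4r_0)\le Cs+E(\sqrt s,R_0+3r_0)\le Cs .\qedhere
\]
\end{proof}

\section{Determining the perturbation}

We continue to assume (H), and put $R_1=R_0+5r_0<1$. The following estimate takes the place of the usual integral identity.

\begin{prop}\label{prop_identity}
Let $R_1<R'<R<1$, and let $\theta\in C^\infty(\R^n)$ vanish for $|x|\le R'$ and equal one for $|x|\ge R$. There are $C$ and $N$ with the following property. If $u,v\in L^2(\Sigma)$, $L_2u=0$, $L_1^tv=0$, $\tau$ is large, and $\beta,\beta'\in\R^n$ have length at most $\tau$, then
\begin{equation}\label{eq_identity}
\Big|\int_\Sigma\theta v\,(L_1-L_2)u\,dx\Big|\le C\tau^Ne^{R|\beta+\beta'|}\|e^{-\beta\cdot x}u\|_\Sigma\|e^{-\beta'\cdot x}v\|_\Sigma .
\end{equation}
\end{prop}

\begin{proof}
Let $S=\{R_1<|x|<5/4\}$. For $x_0\in S$ and small $r$, take $\chi\in C_0^\infty(B(x_0,3r))$ equal to one on $B(x_0,2r)$, and define
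\[
Tu(x)=\int K(x,y)\,L_2(\chi u)(y)\,dy,\qquad x\in B(x_0,r).
\]
The function $L_2(\chi u)$ is supported in $2r\le|y-x_0|\le3r$. Since $L_2^tK(x,\cdot)=0$ away from $x$, the value $Tu(x)$ is the same for all cutoffs which have small support and equal one near $x$. Thus $Tu$ is well defined on $S$, and $L_1Tu=0$. For $|x|>1$ we have $Tu=G_2L_2(\chi u)=u$.

By Proposition \ref{prop_poly} and \eqref{eq_int}, $\|Tu\|_{B(x_0,r)}\le Cr^{-N}\|u\|_{B(x_0,4r)}$ for some $N$. Taking $r=1/\tau$ and summing over a cover with bounded overlap, we get
\[
\|e^{-\beta\cdot x}Tu\|_S\le C\tau^N\|e^{-\beta\cdot x}u\|_\Sigma .
\]
By \eqref{eq_int}, the derivatives of $u$ and $Tu$ of order at most $2m$ obey the same bound on $\supp\nabla\theta$, with a larger $N$. Now $\theta(u-Tu)$ belongs to $H^{2m}_{\rm comp}(S)$, and hence
\[
0=\int vL_1(\theta(u-Tu))=\int\theta v\,(L_1-L_2)u+\int v\,[L_1,\theta](u-Tu).
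\]
The last integrand is supported in $|x|\le R$, which gives \eqref{eq_identity}.
\end{proof}

We shall insert into \eqref{eq_identity} the standard complex geometric optics solutions \cite{SU,KLU2}. We recall their construction by the method of \cite{Ha}, to make clear that bounded coefficients suffice.

\begin{prop}\label{prop_cgo}
Let $a$ be an affine function, with $a=1$ if $m=1$. For $\zeta\in\C^n$ with $\zeta\cdot\zeta=0$ and $|\zeta|$ large, the equations $Lu=0$ and $L^tv=0$ have solutions in $\Sigma$ of the form $u=e^{\zeta\cdot x}(a+r)$ and $v=e^{\zeta\cdot x}(1+r')$, where
\[
\|r\|_\Sigma+\|r'\|_\Sigma\le C|\zeta|^{-1},\qquad\|\nabla r\|_\Sigma\le C .
\]
\end{prop}

\begin{proof}
After a rotation, $\zeta=s(e_1+ie_2)$. Extend the coefficients by zero to $(-\pi,\pi)^n$, and expand in the basis $e^{i\xi\cdot x}$, $\xi\in\mathbb Z^n+e_1/2$. On this lattice the symbol $-|\xi|^2-2s\xi_2+2is\xi_1$ of $\Delta+2\zeta\cdot\nabla$ has modulus at least $c(s+|\xi|)$. Let $G_\zeta$ be the inverse multiplier and $D_\zeta=D-i\zeta$. On $L^2$ we have $\|G_\zeta^m\|=\cO(s^{-m})$ and $\|D_\zeta G_\zeta^m\|=\cO(s^{1-m})$. Since $(\Delta+2\zeta\cdot\nabla)^ma=0$, it suffices to take $r=G_\zeta^mg$ and to solve
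\[
g=-(A\cdot D_\zeta+q)(a+G_\zeta^mg),\qquad r'=G_\zeta^m\big(D_\zeta\cdot(A(1+r'))-q(1+r')\big).
\]
In both equations the linear part has norm $\cO(s^{-1})$ on $L^2$. We obtain $r'=\cO(s^{-1})$, while $g=\cO(s)$ for $m\ge2$ and $g=\cO(1)$ for $m=1$. The bounds follow.
\end{proof}

\begin{prop}\label{prop_local}
Under \textup{(H)}, the coefficients of $L_1$ and $L_2$ agree in a neighborhood of the unit sphere.
\end{prop}

\begin{proof}
We use the following fact. Let $g\in\mathcal E'(\R^n)$ and $|e|=1$. Suppose that for each fixed real $\xi\perp e$,
\begin{equation}\label{eq_laplace}
\langle g,e^{(\sigma e+i\xi)\cdot x}\rangle=\cO(\sigma e^{c\sigma}),\qquad\sigma\to+\infty,
\end{equation}
with $c$ independent of $\xi$. Then $\supp g\subset\{x\cdot e\le c\}$. Indeed, the left hand side multiplied by $e^{-c\sigma}$ is entire of exponential type in $\sigma$, and is polynomially bounded on the imaginary axis and on the positive real axis. By the Phragm\'en--Lindel\"of principle it is polynomially bounded in the right half-plane, and the Paley--Wiener theorem applies.

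Fix $e$ and $\xi$, and choose orthonormal coordinates with $e=e_n$ and $\xi=|\xi|e_1$. For large $\sigma$ set
\[
k=\sigma e+i\xi,\qquad\nu_1=\frac{\sigma e_1-i|\xi|e_n}{(\sigma^2-|\xi|^2)^{1/2}},\qquad\nu_j=e_j\quad(2\le j\le n-1).
\]
These vectors $\nu_j$ are bounded, and for the bilinear product they are orthonormal and orthogonal to $k$. Given $j$, we can choose $l\ne j$ because $n\ge3$. Let
\[
\zeta=\frac k2+\tau\nu_j\pm i\Big(\tau^2+\frac{k\cdot k}4\Big)^{1/2}\nu_l,\qquad\zeta'=k-\zeta,
\]
where, with $\theta$, $R$ and $N$ as in Proposition \ref{prop_identity},
\[
\tau=e^{2\kappa\sigma},\qquad\kappa=\frac{1-R}{2N+1}.
\]
Then $\zeta\cdot\zeta=\zeta'\cdot\zeta'=0$, both vectors have length comparable to $\tau$, and $\zeta/\tau=\nu_j\pm i\nu_l+\cO(\sigma/\tau)$. Take the solutions $u=e^{\zeta\cdot x}(a+r)$ of $L_2u=0$ and $v=e^{\zeta'\cdot x}(1+r')$ of $L_1^tv=0$.

Let $m\ge2$ and $B=\theta(A^{(1)}-A^{(2)})$. The differences of the coefficients vanish for $|x|>1$. Dividing \eqref{eq_identity} by $\tau$, we therefore get
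\[
(\nu_j\pm i\nu_l)\cdot\int aB\,e^{k\cdot x}dx=\cO(\sigma\tau^{-1}e^\sigma+\tau^Ne^{R\sigma})=\cO(e^{(1-\kappa)\sigma}).
\]
Adding the two signs bounds the component of the integral along each $\nu_j$. Hence
\[
k\wedge\int aB\,e^{k\cdot x}dx=\cO(\sigma e^{(1-\kappa)\sigma}).
\]
Viewing $B$ as a $1$-form, this is \eqref{eq_laplace} for the components of $d(aB)$, with $c=1-\kappa$. The number $\kappa$ does not depend on $e$, $\xi$ or $a$. Thus $d(aB)=0$ in $|x|>1-\kappa$ for every affine $a$. Taking $a=1$ and $a=x_j$, we find $dx_j\wedge B=0$ there for all $j$. So $A^{(1)}=A^{(2)}$ for $|x|>1-\kappa$.

Now let $m\ge1$. Choose new $R'$, $R$ and $\theta$ so that $A^{(1)}=A^{(2)}$ on $\supp\theta$, define $\kappa$ and $\tau$ accordingly, and take $a=1$. Then \eqref{eq_identity} gives
\[
\int\theta(q^{(1)}-q^{(2)})e^{k\cdot x}dx=\cO(\tau^{-1}e^\sigma+\tau^Ne^{R\sigma})=\cO(e^{(1-\kappa)\sigma}).
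\]
By \eqref{eq_laplace} again, $q^{(1)}=q^{(2)}$ for $|x|>1-\kappa$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_clamped}]
Let $\Omega'$ and $G_j$ be given by Proposition \ref{prop_green}, and let $B$ be the ball on which the $G_j$ agree. Consider the largest open subset of $\Omega'$ on which the coefficients of $L_1$ and $L_2$ agree almost everywhere, and let $U$ be its component containing $B$.

The Green operators agree on $U$. To see this, let $f$ be supported in $B$. Then $(G_1-G_2)f$ is annihilated by $L_1$ in $U$ and vanishes in $B$, so it vanishes in $U$. By transposition, if $g$ vanishes outside $U$, then $(G_1^t-G_2^t)g$ vanishes in $B$. This function is annihilated by $L_1^t$ in $U$, so it also vanishes in $U$.

Suppose that $U\ne\Omega'$. Choose $x_0\in U$ so close to a point of $\p U\cap\Omega'$ that $B(x_0,4r)\subset\Omega'$, where $r=\operatorname{dist}(x_0,\p U)$. After a translation and a dilation we may assume that $x_0=0$ and $r=1$. The Kelvin transforms
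\[
\mathcal Ku(x)=|x|^{2m-n}u(x/|x|^2),\qquad\mathcal K'f(x)=|x|^{-2m-n}f(x/|x|^2)
\]
satisfy $\Delta^m\mathcal K=\mathcal K'\Delta^m$. Hence the operators $\mathcal K'L_j\mathcal K^{-1}$ on $\Sigma$ are again of the form $\mathcal L_{A,q}$ with bounded coefficients, and with $A=0$ if $m=1$. They have the Green operators $\mathcal KG_j(\mathcal K')^{-1}$, and they satisfy (H). By Proposition \ref{prop_local}, the coefficients of $L_1$ and $L_2$ agree in a ball centered at $x_0$ of radius greater than $r$. This ball lies in $U$, contrary to the definition of $r$. Thus $U=\Omega'\supset\Omega$.
\end{proof}

\section{Measurements on disjoint sets}

We now prove Theorem \ref{thm_disjoint}. The second operator will be the transpose of the first, reflected in the plane $x_1=1/2$. Equality of the data then reduces to a single scalar identity.

For a real $2\times2$ matrix function $V\in C^2([0,1])$ and $\mu>0$, let $S_V(t,\mu)$ solve
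\[
S''=(\mu+V)S,\qquad S(0)=0,\quad S'(0)=I .
\]
We use the classical Gelfand--Levitan representation. On the triangle $\xi,\eta\ge0$, $\xi+\eta\le1$, consider the equation
\begin{equation}\label{eq_GL}
H(\xi,\eta)=\frac12\int_\eta^\xi V(t)\,dt+\int_0^\xi\!\!\int_0^\eta V(\alpha+\beta)H(\alpha,\beta)\,d\beta\,d\alpha .
\end{equation}
The double integral is an operator on $C^3$ of norm $\cO(\|V\|_{C^2})$. For small $V$ there is thus a unique solution $H\in C^3$. It depends analytically on $V$, and $H(\eta,\xi)=-H(\xi,\eta)$. Put $s_\mu(t)=\mu^{-1/2}\sinh(\mu^{1/2}t)$. Using $H_{\xi\eta}=V(\xi+\eta)H$, one checks by differentiation that
\[
S_V(t,\mu)=s_\mu(t)I+\int_0^tH\Big(\frac{t+s}2,\frac{t-s}2\Big)s_\mu(s)\,ds .
\]
Let $k_V(s)=H(\frac{1+s}2,\frac{1-s}2)$, an odd $C^3$ function on $[-1,1]$. From \eqref{eq_GL},
\begin{equation}\label{eq_kV}
4k_V'(1)=V(0)+V(1)-\int_0^1\!\!\int_0^\alpha V(\alpha)V(\beta)\,d\beta\,d\alpha .
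\end{equation}

Let $\gamma(t)=5(2t-1)^3-3(2t-1)$. Then $\gamma(1-t)=-\gamma(t)$ and $\int_0^1(1-2t)\gamma(t)\,dt=0$. For $\varepsilon\in\R$ and real $a\in C^2([0,1])$ with $a(1-t)=a(t)$, set
\[
V_\pm=\begin{pmatrix}\pm a&\varepsilon\\ \pm\varepsilon\gamma&\mp a\end{pmatrix},\qquad\Phi(a,\varepsilon)=(k_{V_+})_{11}-(k_{V_+})_{22}.
\]
We have $\Phi(0,0)=0$, and the derivative of $\Phi$ in $a$ at $(0,0)$ is
\[
a\mapsto\int_{(1-s)/2}^{(1+s)/2}a(t)\,dt .
\]
This is an isomorphism from the symmetric $C^2$ functions on $[0,1]$ onto the odd $C^3$ functions on $[-1,1]$. By the implicit function theorem, for small $\varepsilon\ne0$ there is $a$, of size $\cO(\varepsilon)$ in $C^2$, with $\Phi(a,\varepsilon)=0$. The two diagonal entries of $S_{V_+}(1,\mu)$ are then equal for every $\mu$. Subtracting the diagonal entries in \eqref{eq_kV}, we also get
\[
0=4a(0)-\varepsilon^2\int_0^1(1-2t)\gamma(t)\,dt,
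\]
so that $a(0)=a(1)=0$.

Let $X^\sharp$ denote the matrix $X$ with its diagonal entries interchanged. Then $(XY)^\sharp=Y^\sharp X^\sharp$ and $V_-(1-t)^\sharp=V_+(t)$. Hence $Y(t)=S_{V_-}(1-t,\mu)^\sharp$ solves $Y''=Y(\mu+V_+)$, and $YS_{V_+}'-Y'S_{V_+}$ is constant. Its values at $0$ and $1$ give $S_{V_-}(1,\mu)^\sharp=S_{V_+}(1,\mu)$. Consequently,
\begin{equation}\label{eq_S}
S_{V_-}(1,\mu)=S_{V_+}(1,\mu)\quad\text{for all }\mu>0 .
\end{equation}

Regard $a$ and $\gamma$ as functions of $x_1$, and define on $\Omega=(0,1)^n$
\[
L_\pm=(\Delta\pm a)(\Delta\mp a)\mp\varepsilon^2\gamma=\Delta^2\mp2a'\p_{x_1}\mp a''-a^2\mp\varepsilon^2\gamma .
\]
These operators satisfy (A) when $\varepsilon$ is small. They are different, because equality would force $a'=0$ and then $\gamma=0$. The equation $L_\pm u=0$ is equivalent to
\[
\Delta U=V_\pm U,\qquad U=\big(u,\ \varepsilon^{-1}(\Delta\mp a)u\big).
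\]

Let $\Gamma_1$ and $\Gamma_2$ be the open faces $x_1=1$ and $x_1=0$. Let $\phi$ be a Dirichlet eigenfunction of $-\Delta$ on $(0,1)^{n-1}$ with eigenvalue $\mu$, and let $c\in\C^2$. The solution $U=S_{V_\pm}(x_1,\mu)\,c\,\phi(x_2,\dots,x_n)$ has vanishing Navier data off $\Gamma_1$. Put $J=\operatorname{diag}(1,\varepsilon)$. Since $a(0)=a(1)=0$, we have
\[
(u,\Delta u)|_{\Gamma_1}=JS_{V_\pm}(1,\mu)\,c\,\phi,\qquad(\p_\nu u,\p_\nu\Delta u)|_{\Gamma_2}=-Jc\,\phi .
\]
The matrices $S_{V_\pm}(1,\mu)$ are invertible by (A) and equal by \eqref{eq_S}. So the two Dirichlet--to--Neumann maps agree on $\Gamma_2$ for all inputs that are finite combinations of eigenfunctions on $\Gamma_1$. These inputs are dense in $H^1_0(\Gamma_1)^2$, and their closure in $H^{1/2}(\p\Omega)^2$ contains all data supported in $\Gamma_1$. This proves Theorem \ref{thm_disjoint}.

\end{document}
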